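\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\hc}{\hat c}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}

\begin{document}

\title[Min-max hypersurfaces and the hyperspherical radius]{Min-max hypersurfaces, scalar curvature and the hyperspherical radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend to all dimensions the sharp size estimate for index one minimal spheres in three-manifolds, and the rigidity theorem of Marques and Neves. In an $n$-manifold with scalar curvature at least $n(n-1)$, a closed two-sided spin minimal hypersurface of Morse index at most $n$ has hyperspherical radius at most one. If the radius is one, the ambient manifold is closed with non-negative Ricci curvature, $n\geq4$, and the hypersurface realizes the width, then the manifold is the unit sphere. The estimate also has a version for constant mean curvature, which generalizes the Christodoulou--Yau inequality.
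\end{abstract}

\maketitle

\section{Introduction}

The second variation of area ties the intrinsic geometry of a minimal hypersurface to the ambient scalar curvature. For stable hypersurfaces this works in every dimension, and it is the basis of the descent method of Schoen and Yau \cite{SY}. Min-max hypersurfaces are usually unstable, and for them the sharp results are three-dimensional. There, Hersch's balancing argument \cite{He} shows that a minimal sphere of index one in a manifold with $R_g\geq6$ has area at most $4\pi$. Marques and Neves \cite{MN} proved that, on a three-sphere of positive Ricci curvature, the min-max sphere attains this bound only for the round metric.

Our purpose is to prove both statements in higher dimensions. Area is no longer bounded there (see Subsection \ref{models}), so we measure size by an invariant of Gromov \cite{Gr}.

\begin{definition}
The hyperspherical radius $\Rad(\Sigma)$ of a closed connected oriented Riemannian $m$-manifold $\Sigma$ is the supremum of the numbers $r>0$ for which there is a smooth $\frac1r$-Lipschitz map of non-zero degree from $\Sigma$ to the unit sphere $\Sp^m$.
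\end{definition}

The \emph{index} of a closed two-sided hypersurface is the number of negative eigenvalues of $-\Delta-\Ric_g(\nu,\nu)-|A|^2$, where $\nu$ is a unit normal and $A$ is the second fundamental form. We write $H=\tr A$.

\begin{thmA}
Let $(N^n,g)$, $n\geq3$, be a Riemannian manifold with $R_g\geq n(n-1)\kappa$, where $\kappa\in\R$. Let $\Sigma$ be a closed, connected, two-sided, immersed spin hypersurface with constant mean curvature $H$ and index at most $n$. Then
\[
\kappa+\frac{H^2}{(n-1)^2}\leq\frac1{\Rad(\Sigma)^2}.
\]
If equality holds, then $\Sigma$ is isometric to a round sphere, it is totally umbilic, and $R_g=n(n-1)\kappa$ along it.
\end{thmA}

Geodesic spheres in space forms give equality, and the bound $n$ on the index cannot be raised. A hypersurface that is stable under volume preserving variations has index at most one. So Theorem A also extends the Christodoulou--Yau inequality $\kappa+H^2/4\leq4\pi/|\Sigma|$ for stable spheres in three-manifolds \cite{CY}, with $\Rad(\Sigma)$ in place of the area radius.

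Suppose now that $N$ is closed. A \emph{sweepout} is an $L^1$-continuous path of sets of finite perimeter from $\emptyset$ to $N$. The \emph{width} $\omega(N)$ is the infimum, over all sweepouts, of the supremum of the perimeter.

\begin{thmB}
Let $(N^n,g)$, $n\geq4$, be a closed connected spin manifold with $\Ric_g\geq0$ and $R_g\geq n(n-1)$. Let $\Sigma$ be a connected, embedded, separating closed minimal hypersurface of index at most $n$ with $|\Sigma|=\omega(N)$. Then $\Rad(\Sigma)\leq1$, and equality holds if and only if $(N,g)$ is isometric to $\Sp^n$.
\end{thmB}

If $n\leq7$ and $\Ric_g>0$, the Almgren--Pitts min-max hypersurface satisfies these hypotheses. Indeed, it is connected, separating, and of index and multiplicity one \cite{Z,KMN}, and sweepouts in the above sense can be discretized \cite[Section 5]{Z}.

Both theorems rest on an intrinsic inequality.

\begin{thmC}
Let $(\Sigma^m,\gamma)$, $m\geq2$, be a closed connected spin manifold, and let $\lambda_1<\lambda_2\leq\cdots$ be the eigenvalues of $-\Delta+\frac12R_\gamma$. Then
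\[
\lambda_{m+2}\leq\frac{m(m+1)}{2\Rad(\Sigma)^2},
\]
with equality if and only if $\Sigma$ is a round sphere.
\end{thmC}

We comment on the proofs. For Theorem C we construct a test function on the preimage of each hemisphere, and combine two opposite ones by the Borsuk--Ulam theorem. The test function is the norm of a spinor solving a Dirac equation with a potential, a technique we take from Cecchini and Zeidler \cite{CZ}. The difficulty is that the Lichnerowicz formula produces $\frac14R_\gamma$, while the second variation produces $\frac12R_\gamma$. We bridge the gap with a sharp lower bound for the energy of the spinor.

The proof of \cite{MN} uses three-dimensional Ricci flow. For Theorem B we instead reduce the area functional near $\Sigma$ to a function of $n$ variables. The width hypothesis gives this function a local minimum, and the scalar curvature bound makes it superharmonic up to a cubic error. This forces the metric to be round near $\Sigma$. We finish by continuation, as is done for area-minimizing spheres in \cite{BBN}.

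Llarull's theorem \cite{Ll} states that $\min R_\gamma\leq m(m-1)/\Rad(\Sigma)^2$. Versions of it for the \emph{first} eigenvalue of the Dirac operator or of $-\Delta+cR_\gamma$ are due to B\"ar \cite{Ba}, Chai, Pyo and Wan \cite{CPW}, and Chow \cite{Ch}. These apply to stable hypersurfaces. The three-dimensional min-max rigidity was extended in \cite{So,MN2}, and Eichmair \cite{E} proved an earlier isoperimetric version.

When $\kappa\leq0$ and $\Sigma$ is the mean convex boundary of a compact spin domain, the inequality of Theorem A is known without any hypothesis on the index \cite{Gr,CHZ,BTW,AL}. For $\kappa>0$ no such statement is possible, because of the counterexamples to Min-Oo's conjecture by Brendle, Marques and Neves \cite{BMN}. As far as we know, there was no sharp estimate for unstable hypersurfaces when $\kappa>0$ and $n\geq4$.

Section \ref{prelim} contains notation and examples. In Section \ref{hemi} we construct the test functions. Theorems C and A are proved in Section \ref{ineq}, and Theorem B in Section \ref{rigid}. An expansion for nearly round spheres is left to the Appendix.

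\section{Hypersurfaces of low index}\label{prelim}

\subsection{The Jacobi operator}

Throughout, $n=m+1$ and
\[
\lambda_*=\frac{m(m+1)}2,\qquad P=-\Delta+\frac12R_\gamma .
\]
We write $g_0$ for the metric of $\Sp^m\subset\R^n$, $d\mu_0$ for its volume form, and $x_1,\dots,x_n$ for the coordinate functions. On $\Sp^m$ the first $m+2$ eigenfunctions of $P$ are $1,x_1,\dots,x_n$, and $\lambda_2=\dots=\lambda_{m+2}=\lambda_*$.

For a two-sided hypersurface with induced metric $\gamma$, the Gauss equation gives
\begin{equation}\label{jacobi}
-\Delta-\Ric_g(\nu,\nu)-|A|^2=P-U,\qquad U=\tfrac12\big(R_g+|A|^2+H^2\big).
\end{equation}

\subsection{Models}\label{models}

Let $n\geq4$ and $N=\Sp^2(r)\times\Sp^{n-2}(L)$, with $2/r^2=n(n-1)$. Then $\Ric_g>0$ and $R_g\geq n(n-1)$. The Jacobi operator of $\Sp^2(r)\times\Sp^{n-3}(L)$ is $-\Delta-(n-3)/L^2$. For large $L$ this hypersurface has index one and arbitrarily large area.

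Next, let $dt^2+h(t)^2g_0$ be the metric of scalar curvature $n(n-1)$, defined for small $|t|$, with $h(0)=r$ and $h'(0)=0$. The slice $t=0$ is totally geodesic, has radius $r$, and has Jacobi operator $P-\lambda_*$. For $r$ slightly larger than $1$ its index is $n+1$. So Theorem A fails for index $n+1$.

\section{An eigenvalue estimate over hemispheres}\label{hemi}

In this section $(\Sigma^m,\gamma)$ is closed, connected and spin, and $\Phi:\Sigma\to\Sp^m$ is a smooth $1$-Lipschitz map of positive degree. Let $\delta_\Phi(p)$ be the Hilbert--Schmidt distance from $d\Phi_p$ to the orientation preserving linear isometries, and put
\[
\mathcal E(f)=\int\Big(|\nabla f|^2+\tfrac12\big(R_\gamma+\delta_\Phi^2\big)f^2\Big).
\]

\subsection{A boundary value problem}

We follow \cite[Section 2.3]{CHZ}. The spinor bundle $\mathcal S$ of $T\Sigma\oplus\Phi^*T\Sp^m$ has a metric connection and two parallel Clifford multiplications, $c$ by $T\Sigma$ and $\hc$ by $\Phi^*T\Sp^m$. They satisfy
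\[
c(e)^*=-c(e),\quad c(e)^2=-|e|^2,\quad \hc(v)^*=\hc(v),\quad \hc(v)^2=|v|^2,
\]
and $c(e)$ anticommutes with $\hc(v)$. For an orthonormal frame $e_i$ we write
\[
c_i=c(e_i),\quad v_i=d\Phi(e_i),\quad D=\sum_ic_i\nabla_i,\quad T=-\sum_ic_i\hc(v_i),
\]
and $\hc(u\wedge v)=\frac12[\hc(u),\hc(v)]$. The endomorphism $T$ is Hermitian, and
\begin{equation}\label{Tsquare}
T^2=|d\Phi|^2-\sum_{i\neq j}c_ic_j\hc(v_i\wedge v_j).
\end{equation}
The curvature of the target acts on $\mathcal S$ by $\frac12\hc(v_i\wedge v_j)$. So the Lichnerowicz formula reads
\begin{equation}\label{lich}
D^2=\nabla^*\nabla+\tfrac14\big(R_\gamma-T^2+|d\Phi|^2\big).
\end{equation}

The grading $\mathcal S=\mathcal S^+\oplus\mathcal S^-$ is given by the product of the commuting involutions $\tau_i=-c_i\hc(\epsilon_i)$, where $e_i$ and $\epsilon_i$ are positive orthonormal bases. Choose them so that $v_i=l_i\epsilon_i$ with $1\geq l_1\geq\dots\geq l_{m-1}\geq|l_m|$. Then $T=\sum l_i\tau_i$. On each joint eigenspace in $\mathcal S^+$ an even number of the $\tau_i$ equal $-1$. Hence
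\begin{equation}\label{defect}
m-T\geq\sum_i(1-l_i)\geq\delta_\Phi\qquad\text{on }\mathcal S^+.
\end{equation}

The following index formula is due to Lott \cite{Lo} for even $m$, and to Cecchini, Hirsch and Zeidler in general.

\begin{theo}[{\cite[Section 2.3 and Appendix]{CHZ}}]\label{index}
Let $M$ be a compact spin $m$-manifold with outward normal $\bn$, and let $\Psi:(M,\partial M)\to(B,\partial B)$ be a smooth map to a Euclidean ball with outward normal $\br$. On the spinor bundle of $TM\oplus\Psi^*TB$, the operator $D:\mathcal S^+\to\mathcal S^-$ with boundary condition $c(\bn)\psi=\hc(\br)\psi$ is elliptic, and its index is $\deg\Psi$.
\end{theo}

\subsection{The estimate}

Fix $e\in\Sp^m$ and let $x=\langle\cdot,e\rangle$. On the hemisphere $\{x>0\}$ put $W=-\nabla x/x$. Since $\nabla^2x=-xg_0$,
\begin{equation}\label{gradW}
\nabla_vW=v+\langle W,v\rangle W .
\end{equation}

\begin{lemma}\label{robin}
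Suppose $0$ is a regular value of $x\circ\Phi$, and let $M_t=\{x\circ\Phi\geq t\}$. There is a constant $C$ such that, for every small $t>0$, some non-zero Lipschitz function $f\geq0$ on $M_t$ satisfies
\[
\mathcal E(f)+\Big(\frac1t-C\Big)\int_{\partial M_t}f^2\leq\lambda_*\int_{M_t}f^2 .
\]
\end{lemma}

\begin{proof}
{\bf Step 1: Construction of the spinor.}

Let $\br=W/|W|$. Trivialize the tangent bundle of the cap $\{x\geq t\}$ by parallel transport from $e$. Then $\br$ becomes the normal of a Euclidean ball, and $D+\hc(W)$ differs from the operator of Theorem \ref{index} by a term of order zero. Its index is therefore $\deg\Phi>0$. So there is a smooth section $\psi\neq0$ of $\mathcal S^+$ with
\begin{equation}\label{dirac}
D\psi=-\hc(W)\psi\ \text{ in }M_t,\qquad c(\bn)\psi=\hc(\br)\psi\ \text{ on }\partial M_t .
\end{equation}
We take $f=|\psi|$.

For a Hermitian endomorphism $S$ write $\langle S\rangle=\langle S\psi,\psi\rangle$. Decompose $v_j=\zeta_j\br+\xi_j$ with $\xi_j\perp\br$, and put
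\[
Z=-\sum_j\zeta_jc_j\hc(\br),\qquad Y=-\sum_jc_j\hc(\xi_j),\qquad Z\circ Y=\tfrac12(ZY+YZ).
\]
Thus $T=Z+Y$. Where $W=0$ we let $\br$ be any unit vector; $Z$ and $Y$ will always be multiplied by $|W|^2$. The linear map $e_j\mapsto\xi_j$ has norm at most $1$ and rank at most $m-1$, so $\sum|\xi_j|^2\leq m-1$.

\medskip\noindent
{\bf Step 2: Three identities.}

Integrating \eqref{lich} and using \eqref{dirac} gives
\begin{equation}\label{id0}
\int_{M_t}\Big(2|\nabla\psi|^2+\tfrac12R_\gamma f^2\Big)=\int_{M_t}\Big\langle2|W|^2+\tfrac12\big(T^2-|d\Phi|^2\big)\Big\rangle+2\int_{\partial M_t}\re\langle\mathcal D\psi,\psi\rangle,
\end{equation}
where $\mathcal D=\sum_\alpha c(\bn)c_\alpha\nabla_\alpha$ and the $e_\alpha$ are tangent to $\partial M_t$. The Hermitian involution $\sigma=-c(\bn)\hc(\br)$ fixes $\psi$ and anticommutes with each $c(\bn)c_\alpha$. So $\mathcal D\psi=-\sigma\mathcal D\psi+O(f)$, and $2|\re\langle\mathcal D\psi,\psi\rangle|\leq Cf^2$. Here $C$ depends only on the derivatives of $\bn$ and $\br\circ\Phi$, which are bounded as $t\to0$.

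Next let $X_1=\sum_i\langle-c_i\hc(W)\rangle e_i$. By \eqref{gradW} and \eqref{dirac},
\begin{equation}\label{id1}
\diver X_1=\big\langle T+|W|^2(Z-2)\big\rangle,\qquad \langle X_1,\bn\rangle=|W|f^2 .
\end{equation}

Finally let $a_j=\hc(v_j\wedge W)=\hc(\xi_j)\hc(W)$, which is skew-Hermitian and commutes with the $c_i$. Put $X_2=\sum_{i\neq j}\langle c_ic_ja_j\rangle e_i$. In $\diver X_2$ the terms containing $\nabla d\Phi$ cancel, because $\nabla d\Phi$ is symmetric. By \eqref{gradW} and \eqref{Tsquare}, the terms containing $\nabla W$ give
\[
\sum_{i\neq j}\big\langle c_ic_j\hc(v_j\wedge v_i)+|W|^2\zeta_ic_ic_j\hc(\xi_j)\hc(\br)\big\rangle=\big\langle T^2-|d\Phi|^2+|W|^2Z\circ Y\big\rangle .
\]
For fixed $j$ we have $\sum_{i\neq j}c_ic_j\nabla_i=-c_jD-\nabla_j$. So the terms containing $\nabla\psi$ give $2\re\sum_j\langle\nabla_j\psi+c_jD\psi,a_j\psi\rangle$. By \eqref{dirac},
\[
\sum_j\langle c_jD\psi,a_j\psi\rangle=-|W|^2\langle Y\rangle,\qquad\sum_j\langle\nabla_j\psi,-c_j\hc(W)\psi\rangle=-|W|^2f^2 .
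\]
Setting $b_j=(\hc(\xi_j)-c_j)\hc(W)\psi$, we arrive at
\begin{equation}\label{id2}
2\re\sum_j\langle\nabla_j\psi,b_j\rangle=\diver X_2-\big\langle T^2-|d\Phi|^2+|W|^2(Z\circ Y-2Y+2)\big\rangle .
\end{equation}
The normal component of $X_2$ is a sum of $m-1$ terms, and $\langle X_2,\bn\rangle\leq(m-1)|W|f^2$.

\medskip\noindent
{\bf Step 3: A lower bound for the energy.}

Let $u$ be a unit vector in a real inner product space. Separating the components parallel and orthogonal to $u$, we see that for all vectors $p,b$
\[
\langle p,u\rangle^2-2|p|^2\leq2\langle p,b\rangle+\tfrac12\big(|b|^2+\langle b,u\rangle^2\big).
\]
Where $f\neq0$, apply this with $u=\psi/f$, $p=\nabla_j\psi$ and $b=b_j$. We have
\[
\sum_j|b_j|^2=|W|^2\Big\langle m+\sum_j|\xi_j|^2-2Y\Big\rangle\leq|W|^2\langle2m-1-2Y\rangle .
\]
Moreover $\re\langle b_j,\psi\rangle=\langle X_1,e_j\rangle$ and $|X_1|\leq|W|f^2$. Summing over $j$ and using \eqref{id2},
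\begin{equation}\label{hardy}
|\nabla f|^2-2|\nabla\psi|^2\leq\diver X_2+\big\langle|d\Phi|^2-T^2+|W|^2(Y-Z\circ Y+m-2)\big\rangle .
\end{equation}
This also holds almost everywhere on $\{f=0\}$, where $\nabla f$ and the right-hand side vanish.

Now integrate \eqref{hardy}, add \eqref{id0}, and add $m$ times the integral of \eqref{id1}. The result is
\begin{multline}\label{total}
\int_{M_t}\Big(|\nabla f|^2+\tfrac12R_\gamma f^2+\tfrac12|(m-T)\psi|^2\Big)+\int_{\partial M_t}(|W|-C)f^2\\
\leq\int_{M_t}\tfrac12\big(m^2+|d\Phi|^2\big)f^2+\int_{M_t}|W|^2\big\langle Y-Z\circ Y+mZ-m\big\rangle .
\end{multline}

\medskip\noindent
{\bf Step 4: The last integral is non-positive.}

At a given point choose the frame so that $\zeta_j=0$ for $j\geq2$. Let $Y'=-\sum_{j\geq2}c_j\hc(\xi_j)$. Then $Z$ commutes with $Y'$ and anticommutes with $Y-Y'$, so $Z\circ Y=ZY'$. Since $Z\leq1$ and $Y'\leq m-1$,
\begin{align*}
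Y-Z\circ Y+mZ&=-c_1\hc(v_1)+(1-Z)Y'+(m-1)Z\\
&\leq1+(m-1)(1-Z)+(m-1)Z=m .
\end{align*}
The lemma follows from \eqref{total} and \eqref{defect}, because $|d\Phi|^2\leq m$ and $|W|\geq\frac1t-1$ on $\partial M_t$.
\end{proof}

\begin{prop}\label{dirichlet}
Suppose the Lipschitz constant of $\Phi$ is less than $1$. For every $e\in\Sp^m$ and $\varepsilon>0$ there is a function $f\geq0$ in $H^1(\Sigma)$, compactly supported in $D_e=\{\langle\Phi,e\rangle>0\}$, with $\int f^2=1$ and $\mathcal E(f)\leq\lambda_*+\varepsilon$.
\end{prop}

\begin{proof}
Assume first that $0$ is a regular value of $\langle\Phi,e\rangle$. Normalize the functions of Lemma \ref{robin} in $L^2$, and transplant them to $M_0$ by diffeomorphisms that converge to the identity as $t\to0$. They are bounded in $H^1$ and their traces tend to zero. A weak limit $f\in H^1_0(M_0)$ has $\int f^2=1$ and $\mathcal E(f)\leq\lambda_*$.

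For arbitrary $e$, take a M\"obius transformation $\Psi$ close to the identity such that $\Psi^{-1}$ maps the closed hemisphere centered at $e$ into its interior. Then $\Psi\circ\Phi$ is $1$-Lipschitz and $\delta_{\Psi\circ\Phi}$ is uniformly close to $\delta_\Phi$. Also $\{\langle\Psi\circ\Phi,e'\rangle\geq0\}\subset D_e$ for $e'$ near $e$. By parametric transversality, $0$ is a regular value of $\langle\Psi\circ\Phi,e'\rangle$ for almost every $e'$. Apply the first case to $\Psi\circ\Phi$ and such an $e'$.
\end{proof}

\section{The index-radius inequality}\label{ineq}

\begin{proof}[Proof of Theorem C]
Rescale so that $\Rad(\Sigma)=1$. There are numbers $L_k\to1$ and smooth maps $\Phi_k:\Sigma\to\Sp^m$ of non-zero degree with Lipschitz constant less than $L_k$. After a reflection the degrees are positive. We apply Proposition \ref{dirichlet} to $\Phi_k$ and the metric $L_k^2\gamma$, and write $\delta_k$ for the function $\delta_{\Phi_k}$ of that metric. Let $\varphi_1>0,\varphi_2,\dots$ be the eigenfunctions of $P$.

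\medskip\noindent
{\bf Step 1: The inequality.}

Fix $k$ and take $\varepsilon=1/k$. The function given by Proposition \ref{dirichlet} for $e$ is supported in $D_{e'}$ for all $e'$ in a neighborhood of $e$. Cover $\Sp^m$ by finitely many such neighborhoods, with functions $f^j$ and a subordinate partition of unity $\theta_j$. Define
\[
f_e=\Big(\sum_j\theta_j(e)(f^j)^2\Big)^{1/2}.
\]
Then $f_e$ is supported in $D_e$, has unit norm, and depends continuously on $e$ in $L^2$. By Cauchy--Schwarz, $|\nabla f_e|^2\leq\sum\theta_j(e)|\nabla f^j|^2$. So $\mathcal E(f_e)\leq\lambda_*+1/k$.

Put $\tilde f_e=f_e/\int f_e\varphi_1$. By the Borsuk--Ulam theorem, the map
\[
\Sp^m\ni e\longmapsto\Big(\int\tilde f_e\varphi_2,\dots,\int\tilde f_e\varphi_{m+1}\Big)\in\R^m
\]
takes the same value at some pair $\pm e$. Then $\tilde f_e-\tilde f_{-e}$ is orthogonal to $\varphi_1,\dots,\varphi_{m+1}$. Let $h_k$ be this function, normalized in $L^2(\gamma)$. Its two parts have disjoint supports, so
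\begin{equation}\label{hk}
L_k^{-2}\int\Big(|\nabla h_k|^2+\tfrac12R_\gamma h_k^2\Big)+\tfrac12\int\delta_k^2h_k^2\leq\lambda_*+\frac1k .
\end{equation}
The first integral is at least $\lambda_{m+2}$. Letting $k\to\infty$ gives $\lambda_{m+2}\leq\lambda_*$.

\medskip\noindent
{\bf Step 2: The case of equality.}

Round spheres give equality. Conversely, suppose $\lambda_{m+2}=\lambda_*$. Then $\int\delta_k^2h_k^2\to0$ by \eqref{hk}. A subsequence of $h_k$ converges weakly in $H^1$ and strongly in $L^2$ to a function $h$. It minimizes the Rayleigh quotient among functions orthogonal to $\varphi_1,\dots,\varphi_{m+1}$. So $h$ is an eigenfunction, and $h\neq0$ almost everywhere by unique continuation. The $\delta_k$ are uniformly bounded, so $\delta_k\to0$ in $L^2$.

We now use the proof of Reshetnyak's theorem through the Piola identity (compare \cite{KMS}). Orientation preserving isometries commute with the Hodge star. Hence $*d(x_i\circ\Phi_k)-\Phi_k^*(*dx_i)\to0$ and $\det d\Phi_k\to1$ in $L^2$. On the other hand,
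\[
d\,\Phi_k^*(*dx_i)=-m\,(x_i\circ\Phi_k)\det d\Phi_k\,d\mu_\gamma .
\]
So $\Delta\Phi_k+m\Phi_k\to0$ in $H^{-1}$. A uniformly convergent subsequence of $\Phi_k$ therefore converges strongly in $H^1$. Its limit $\Phi$ solves $\Delta\Phi+m\Phi=0$, so it is smooth, and $\delta_\Phi=0$. Thus $\Phi$ is a Riemannian covering of the simply connected manifold $\Sp^m$, hence an isometry.
\end{proof}

\begin{proof}[Proof of Theorem A]
Since $|A|^2\geq H^2/m$, the potential in \eqref{jacobi} satisfies $U\geq\lambda_*(\kappa+H^2/m^2)$. The index is at most $m+1$, so $\lambda_{m+2}(P)\geq\min U$. Theorem C gives the inequality.

If equality holds, then $\Sigma$ is round and $U\geq\lambda_{m+2}(P)$. If this were strict somewhere, $P-U$ would be negative definite on the span of the first $m+2$ eigenfunctions. So $U\equiv\lambda_*(\kappa+H^2/m^2)$, which means that $|A|^2=H^2/m$ and $R_g=n(n-1)\kappa$ along $\Sigma$.
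\end{proof}

\section{Rigidity of min-max hypersurfaces}\label{rigid}

From now on $m\geq3$. By an \emph{equator} we mean an embedded totally geodesic hypersurface, isometric to $\Sp^m$, along which $\Ric_g(\nu,\nu)=m$. Near an equator we write $g=dt^2+\gamma_t$, and $\mathcal A(u)$ denotes the area of the graph $\{t=u\}$. The second derivative of $t\mapsto\mathcal A(t)$ at $0$ is $-m|\Sp^m|<0$.

\subsection{Local rigidity}

For a metric $\gamma$ on $\Sp^m$, let $q_\gamma$ be the bilinear form of $P-\lambda_*$. Let $\mu_1(\gamma)$ be the first positive eigenvalue of $-\Delta$, and $d(\gamma)=\max\{m-\mu_1(\gamma),0\}$. The next lemma is proved in the Appendix. The constants $c,C>0$ may change from line to line.

\begin{lemma}\label{test}
For $\gamma$ near $g_0$ in $C^{2,\alpha}$ there are functions $f_1,\dots,f_n$, depending smoothly on $\gamma$ and equal to $x_1,\dots,x_n$ at $g_0$, with the following property. If $\gamma$ has volume at least $|\Sp^m|$, then there is $\rho=\rho(\gamma)\geq0$ such that
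\[
\sum_iq_\gamma(f_i,f_i)\leq-c\rho^2+Cd(\gamma)^3,\qquad|q_\gamma(f_i,\chi)|\leq o(1)\rho+Cd(\gamma)^2 .
\]
Here $\chi$ is any function near $1$ in $C^1$, and $o(1)\to0$ as $(\gamma,\chi)\to(g_0,1)$.
\end{lemma}

\begin{prop}\label{local}
Let $\Sigma$ be an equator in a manifold with $R_g\geq n(n-1)$. Suppose that for every small $\eta>0$,
\begin{equation}\label{pass}
\max_{|t|\leq\eta}\mathcal A(u+t)\geq\mathcal A(0)\quad\text{for all $u$ sufficiently small in $C^1$}.
\end{equation}
Then $g$ has sectional curvature $1$ in a neighborhood of $\Sigma$.
\end{prop}

\begin{proof}
{\bf Step 1: Reduction to finite dimensions.}

Let $K$ be the span of $x_1,\dots,x_n$, and $\Pi$ the $L^2(g_0)$-projection onto $K$. The $L^2(g_0)$-gradient of $\mathcal A$ is $E(u)=JH$. Here $H$ is the mean curvature of the graph, and $J$ is the density of $\gamma_t$ with respect to $g_0$, evaluated at $t=u$. The linearization of $E$ at $0$ is $-\Delta-m$, which is invertible on $K^\perp$. By the implicit function theorem there is a smooth family $u_a\in C^{3,\alpha}$, for small $a\in\R^n$, with
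\[
\Pi u_a=\langle a,x\rangle,\qquad E(u_a)\in K,\qquad u_a=\langle a,x\rangle+O(|a|^2).
\]
Let $\Sigma_a$ be the graph of $u_a$, and $F(a)=\mathcal A(u_a)-\mathcal A(0)$. Then $\partial_lF=\int E(u_a)x_l\,d\mu_0$. So $E(u_a)$ is a fixed multiple of $\langle\nabla F,x\rangle$.

For small $\eta$ and $a$, the function $t\mapsto\mathcal A(u_a+t)$ is concave on $[-\eta,\eta]$. Its derivative at $0$ is $\int E(u_a)\,d\mu_0=0$. Hence \eqref{pass} gives
\[
F\geq0=F(0).
\]

Let $Q$ be the quadratic form $D^2\mathcal A(u_a)$. We claim that if $\Pi v=\langle b,x\rangle$, then
\begin{equation}\label{schur}
D^2F(b,b)\leq\max_{t\in\R}Q(v+t).
\end{equation}
Indeed, for a suitable $t$ we have $v+t=\partial_bu_a+z$, with $z$ orthogonal to $K$ and to the constants. Since $\partial_bE(u_a)\in K$, the two summands are $Q$-orthogonal and $Q(\partial_bu_a)=D^2F(b,b)$. Finally $Q(z)\geq0$ for small $a$, because $-\Delta-m$ is coercive on such functions.

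\medskip\noindent
{\bf Step 2: A differential inequality for $F$.}

Let $\gamma$ be the metric of $\Sigma_a$, and $d(a)=d(\gamma)$. Put $\chi=\langle\partial_t,\nu\rangle$ and
\[
G=\tfrac12\big(R_g-n(n-1)+|A|^2+H^2\big)\geq0,\qquad\mathcal G(a)=\int_{\Sigma_a}G .
\]
Note that $\mathcal G(0)=0$. Under the variation $v\partial_t$, the derivative of $H$ is the Jacobi operator applied to $\chi v$, plus $v\langle\partial_t,\nabla H\rangle$. Differentiating $E=JH$ and using \eqref{jacobi}, we get
\[
Q(v)=q_\gamma(\chi v,\chi v)-\int_{\Sigma_a}G\chi^2v^2+\int\big(J\langle\partial_t,\nabla H\rangle+H\partial_tJ\big)v^2\,d\mu_0 .
\]
As $H=E(u_a)/J$, the last bracket equals $\sum_l\beta_l\,\partial_lF$, where the functions $\beta_l$ depend smoothly on $a$.

Lemma \ref{test} applies to $\gamma$, because $F\geq0$. Let $v_i=f_i/\chi$ and $\Pi v_i=\langle b_i,x\rangle$. The vectors $b_i(a)$ are smooth in $a$ and form the standard basis at $a=0$. For small $a$ we have $q_\gamma(\chi,\chi)\leq-c$, while $\mathcal G$ and $\nabla F$ are small. Using $(f_i+t\chi)^2\geq\frac12f_i^2-t^2\chi^2$, we obtain
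\begin{multline*}
Q(v_i+t)\leq q_\gamma(f_i,f_i)-\tfrac12\int_{\Sigma_a}Gf_i^2+\sum_l\partial_lF\int\beta_lv_i^2\,d\mu_0\\
+C|t|\big(|q_\gamma(f_i,\chi)|+|\nabla F|\big)-ct^2 .
\end{multline*}
The second line is at most $C\big(q_\gamma(f_i,\chi)^2+|\nabla F|^2\big)$. Sum over $i$, and use \eqref{schur} and Lemma \ref{test}. The terms in $\rho$ have a non-positive sum, so
\begin{equation}\label{super}
\mathcal LF\leq-c\,\mathcal G+Cd^3,\qquad\mathcal L=\sum_iD^2(b_i,b_i)+\langle\mathbf b,\nabla\rangle .
\end{equation}
The smooth vector field $\mathbf b$ accounts for the terms linear in $\nabla F$ and for $C|\nabla F|^2$.

\medskip\noindent
{\bf Step 3: The error term is controlled by $\mathcal G$.}

Fix a unit vector $\theta$. Along the ray $a=s\theta$, the derivative of the metric has the form $\dot\gamma=2\phi A+\mathrm{Lie}_X\gamma$, with $\phi$ bounded. The function $\mu_1$ is Lipschitz in $s$. At a point where it is differentiable, let $\varphi$ be a normalized eigenfunction. Comparison with the Rayleigh quotient of $\varphi$ minus its mean gives
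\[
\dot\mu_1=-\int\langle\dot\gamma,\mathcal T\rangle,\qquad\mathcal T=d\varphi\otimes d\varphi-\tfrac12\big(|\nabla\varphi|^2-\mu_1\varphi^2\big)\gamma .
\]
The tensor $\mathcal T$ is divergence free, and it is bounded by elliptic estimates. Hence $|\dot\mu_1|\leq C\int|A|\leq C\mathcal G^{1/2}\leq C\mathcal G^{1/3}$. Since $d(0)=0$, H\"older's inequality gives
\begin{equation}\label{ray}
d(s\theta)^3\leq C\Big(\int_0^st^{-1/2}dt\Big)^2\int_0^s\mathcal G(t\theta)\,t\,dt\leq Cs\int_0^s\mathcal G(t\theta)\,t\,dt .
\end{equation}

\medskip\noindent
{\bf Step 4: $\mathcal G$ vanishes near the origin.}

Let $\Gamma_r$ be the positive Green function of $\mathcal L$ on the ball $B_r\subset\R^n$. Hueber and Sieveking \cite{HS} proved that, on a bounded $C^{1,1}$ domain, the Green function of such an operator is comparable to that of the Laplacian. Their constants depend only on the domain, the ellipticity and the H\"older norms of the coefficients. After rescaling to the unit ball, $\Gamma_r(0,a)$ is therefore comparable to $|a|^{2-n}(1-|a|/r)$, uniformly for small $r$.

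Since $F(0)=0$ and $F\geq0$ on $\partial B_r$, the representation formula gives $\int\Gamma_r(0,a)\,\mathcal LF\,da\geq0$. With \eqref{super} and \eqref{ray}, this yields
\[
I:=\int_{\Sp^m}\!\int_0^r\mathcal G(s\theta)\,s\Big(1-\frac sr\Big)ds\,d\theta\leq C\int_{\Sp^m}\!\int_0^rd(s\theta)^3s\Big(1-\frac sr\Big)ds\,d\theta\leq Cr^3I .
\]
In the last step we used $1-s/r\leq1-t/r$ for $t\leq s$. So $\mathcal G=0$ on $B_r$ when $r$ is small.

\medskip\noindent
{\bf Step 5: The curvature is constant.}

For $|a|<r$, the hypersurface $\Sigma_a$ is totally geodesic and $R_g=n(n-1)$ along it. For each $x\in\Sp^m$ the map $a\mapsto(u_a(x),du_a(x))$ has invertible differential at $0$, uniformly in $x$. So at every point near $\Sigma$, an open set of hyperplanes is tangent to hypersurfaces $\Sigma_a$.

By the Codazzi equation, $\mathrm{Rm}(X,X',X'',\nu)=0$ for all $X,X',X''\perp\nu$, for an open set of unit vectors $\nu$. This condition is analytic in $\nu$, so it holds for all $\nu$. By Cartan's lemma all sectional curvatures at the point agree. They equal $1$ because $R_g=n(n-1)$.
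\end{proof}

\subsection{Proof of Theorem B}

The inequality is contained in Theorem A. If $N=\Sp^n$, then $\omega(N)=|\Sp^m|$, and a minimal hypersurface with this area is totally geodesic, so it has radius one. Conversely, suppose $\Rad(\Sigma)=1$. By Theorem A and the Gauss equation, $\Sigma$ is an equator. In particular $\omega(N)=|\Sp^m|$.

\medskip\noindent
{\bf Step 1: Every separating equator in $N$ satisfies \eqref{pass}.}

Let $\Omega_t$ be the sublevel sets of the signed distance to the equator. They form a sweepout. Since $\Ric_g\geq0$, the area element along each normal geodesic is non-increasing up to the cut point. So for small $\eta$ and $|t|\geq\eta$, the perimeter of $\Omega_t$ is at most $\max\mathcal A(\pm\eta)<\mathcal A(0)$.

Replace the part $|t|\leq\eta$ of this sweepout by the regions below the following graphs, in order: $su-\eta$ for $s\in[0,1]$, then $u+t$ for $t\in[-\eta,\eta]$, then $(1-s)u+\eta$ for $s\in[0,1]$. For small $u$, the first and third families have area less than $\mathcal A(0)=\omega(N)$. So the second must reach area $\mathcal A(0)$, which is \eqref{pass}.

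\medskip\noindent
{\bf Step 2: Continuation.}

For $s\leq\pi/2$, let $\mathcal B_s=\Sp^m\times(-s,s)$ with the metric $dt^2+\cos^2t\,g_0$. This is a band in $\Sp^n$. Let $s_*$ be the supremum of those $s$ for which the normal exponential map $\iota$ of $\Sigma$ embeds $\mathcal B_s$ isometrically. By Step 1 and Proposition \ref{local}, $s_*>0$.

Suppose $s_*<\pi/2$. By continuity $\iota$ is an isometric immersion of the closed band. We claim that it is injective there. A boundary point and an interior point cannot have the same image, since then two interior points would. If two boundary points had the same image, the two boundary sheets would be tangent there, since they bound disjoint open sets. But a great circle tangent to $\partial\mathcal B_{s_*}$ immediately enters the open band. A common tangent geodesic would then enter both open sets, which is impossible.

So $\iota$ embeds a neighborhood of the closed band. The great hyperspheres contained in the closed band cover it. Their images are equators isotopic to $\Sigma$, hence separating. By Step 1 and Proposition \ref{local}, $g$ has curvature $1$ near the image of the closed band. By the Jacobi equation, $\iota$ embeds a wider band isometrically. This contradicts the choice of $s_*$.

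Thus $s_*=\pi/2$, and $\iota$ isometrically embeds $\Sp^n$ minus its poles. It extends continuously to the poles. The complement of their images in $N$ is connected, so the extension is onto. Small punctured balls in $N$ are connected, so the two poles have different images. Therefore $N$ is isometric to $\Sp^n$. \qed

\appendix

\section{Test functions on nearly round spheres}

\begin{proof}[Proof of Lemma \ref{test}]
{\bf Step 1: Choice of gauge.}

We use the standard transverse traceless slice. Let $X\in C^{3,\alpha}$ be a small vector field orthogonal to the Killing fields. Put $\Psi=(x+X)/|x+X|$ and $g_X=\Psi^*g_0$. Write $\gamma=e^{2w}g_Xe^k$, with $k$ symmetric for $g_X$ and traceless. We look for $X$ such that
\[
\diver_{g_X}k=0,\qquad\int w\,\Psi\,d\mu_{g_X}=0 .
\]
At $\gamma=g_0$ and $X=0$, the derivative of $w$ in $X$ is $-\frac1m\diver X$, and that of $k$ is minus the traceless part of $\mathrm{Lie}_Xg_0$. So the first equation has an elliptic linearization, whose kernel and cokernel are the conformal Killing fields. The linearization of the second is an isomorphism on the span of the fields $\nabla x_i$.

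The implicit function theorem gives $X$, smooth in $\gamma$, for which the second equation holds and $\diver_{g_X}k=g_0(X',\cdot)$ with $X'$ conformal Killing. Now $\diver_{g_X}k$ integrates to zero against $\Psi^*X'$, which is conformal Killing for $g_X$. Since $\Psi$ is close to the identity, this forces $X'=0$.

Define $f_i=e^{-(m-2)w/2}\,x_i\circ\Psi$. After pushing forward by $\Psi$ we may assume that
\[
\gamma=e^{2w}\hat\gamma,\qquad\hat\gamma=g_0e^k,\qquad\tr k=0,\qquad\diver k=0,\qquad\int wx_i\,d\mu_0=0,
\]
with $w$ and $k$ small in $C^{2,\alpha}$. The volume form of $\hat\gamma$ is $d\mu_0$, and all integrals below are taken with it.

Write $w=w_0+w_2+w_3$, where the summands consist of the spherical harmonics of degree $0$, of degree $2$, and of degree at least $3$. Put
\[
\upsilon=\int(e^{mw}-1)\geq0,\qquad s=\|w_2\|_{L^2},\qquad\rho^2=\|k\|_{H^1}^2+\|w_3\|_{H^1}^2+\upsilon .
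\]
Expanding $\upsilon$ shows that $|w_0|\leq C(\rho^2+s^2)$. By the formula for a conformal change of scalar curvature,
\begin{equation}\label{conf}
q_\gamma\big(e^{-(m-2)w/2}\xi,e^{-(m-2)w/2}\xi'\big)=\int\big(\langle\nabla\xi,\nabla\xi'\rangle_{\hat\gamma}+V\xi\xi'\big),
\end{equation}
where
\[
V=\tfrac12R_{\hat\gamma}-\tfrac m2\Delta_{\hat\gamma}w-\tfrac{m(m-2)}4|\nabla w|^2_{\hat\gamma}-\lambda_*e^{2w}.
\]

\medskip\noindent
{\bf Step 2: $\sum_iq_\gamma(f_i,f_i)\leq-c\rho^2+Cs^3$.}

Since $\sum x_i^2=1$, formula \eqref{conf} gives
\[
\sum_iq_\gamma(f_i,f_i)=\int\Big(\tr e^{-k}+\tfrac12R_{\hat\gamma}-\lambda_*\Big)-\int\Big(\tfrac{m(m-2)}4|\nabla w|_{\hat\gamma}^2+\lambda_*(e^{2w}-1)\Big).
\]
By the second variation of total scalar curvature \cite[Theorem 4.60]{Be},
\[
\int\big(R_{\hat\gamma}-m(m-1)\big)=-\tfrac14\int\big(|\nabla k|^2+2|k|^2\big)+o(1)\|k\|_{H^1}^2 .
\]
So the first integral is $-\frac18\int(|\nabla k|^2-2|k|^2)+o(1)\rho^2$. Commuting derivatives gives $\int\nabla_ik_{jl}\nabla_jk_{il}=-m\int|k|^2$, hence $\int|\nabla k|^2\geq m\int|k|^2$. As $m\geq3$, the first integral is at most $-c\|k\|^2_{H^1}+o(1)\rho^2$.

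Next, $e^{2w}-1=\frac2m(e^{mw}-1)-(m-2)w^2+O(|w|^3)$. So the second integral equals
\[
(m+1)\upsilon+\tfrac{m(m-2)}4\int\big(|\nabla w|^2-2(m+1)w^2\big)+O\Big(\int\big(|w|^3+|k||\nabla w|^2\big)\Big).
\]
The quadratic form vanishes on $w_2$ and is coercive on $w_3$. The contribution of $w_0$ and the remainder are bounded by $o(1)\rho^2+Cs^3$. This proves the claim.

\medskip\noindent
{\bf Step 3: $|q_\gamma(f_i,\chi)|\leq o(1)\rho+Cs^2$.}

Use \eqref{conf} with $\xi=x_i$ and $\xi'=e^{(m-2)w/2}\chi$. Note that $\xi'=1+o(1)$ in $C^1$. Since $\Delta x_i=-mx_i$,
\[
\int\big(\langle\nabla x_i,\nabla\xi'\rangle_{\hat\gamma}-mx_i\xi'\big)=o(1)\rho .
\]
The linearization of scalar curvature vanishes on $k$. Hence
\[
V+m=-\tfrac m2\big(\Delta+2(m+1)\big)(w_0+w_3)+V',\qquad\|V'\|_{L^1}\leq o(1)\rho+Cs^2 .
\]
The first term is orthogonal to $x_i$. After an integration by parts, its pairing with $x_i(\xi'-1)$ is $o(1)(\rho+s^2)$. The claim follows.

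\medskip\noindent
{\bf Step 4: $s\leq C(d(\gamma)+\rho)$.}

We have $w_2=\langle Sx,x\rangle$ for a traceless symmetric matrix $S$. Let $e$ be a unit eigenvector for its largest eigenvalue, and $x_e=\langle x,e\rangle$. Then $\int w_2x_e^2\geq cs$. The Rayleigh quotient, for the Laplacian of $\gamma$, of $x_e$ minus its mean is
\[
\frac{m\int x_e^2-(m-2)\int w_2x_e^2+O(\rho+s^2)}{\int x_e^2+m\int w_2x_e^2+O(\rho+s^2)} .
\]
So $\mu_1(\gamma)\leq m-cs+C(\rho+s^2)$, which gives the claim for small $s$. Substituting it into Steps 2 and 3 proves the lemma.
\end{proof}

\end{document}
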